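# Private Learning with Non-smooth Losses in Near-linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study differentially private convex optimization with $n$ observations of a Lipschitz, non-smooth loss in dimension $d$. Privacy has no statistical cost once $n\gtrsim d/\varepsilon^2$, but optimal algorithms with a near-linear number of gradient evaluations were known only for $n\gtrsim d^2/\varepsilon^3$. We close this gap. The optimal empirical and population risks are attained with $\tilde O(n+d)$ first-order oracle calls in expectation, each followed by $\tilde O(d)$ operations. The algorithm samples Gibbs measures through a least-mean-squares recursion with a large constant step-size, after modifying the losses so that their curvature dominates the gradient noise.

## 1. Introduction

Differential privacy [14] is the standard guarantee for learning from sensitive data, and its price is best understood in convex risk minimization. For a convex Lipschitz loss, the optimal excess risk of an $(\varepsilon,\delta)$-private estimator is of order $1/\sqrt n+\sqrt d/(n\varepsilon)$, up to a factor $\sqrt{\log(1/\delta)}$ [4, 5]. Privacy is therefore statistically free when $n\gtrsim d/\varepsilon^2$.

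The computational price is less well understood. Feldman, Koren and Talwar [15] showed that one pass over the data suffices for smooth losses, and left the non-smooth case open. For $\varepsilon=1$, successive works reduced the worst-case number of gradient evaluations from $n^2$ [3, 15] to $n^{3/2}$ [1], $n^{11/8}$ [19] and $n^{4/3}$ [9]. The last method is near-linear when $n\gtrsim d^2/\varepsilon^3$. To our knowledge, the range $d/\varepsilon^2\lesssim n\lesssim d^2/\varepsilon^3$ has remained open.

Existing methods meet one of two obstacles: (a) gradient steps on a non-smooth loss can expand distances, which defeats the usual stability arguments; (b) a sample from a Gibbs measure is private without any smoothness [16], but stochastic samplers take up to $n^2$ short steps.

We remove the second obstacle with an idea from least-squares regression. Dieuleveut and Bach [13], building on [2], observed that gradient noise does not have to be small, provided that its covariance is dominated by the Hessian. The least-mean-squares (LMS) recursion can then use a large constant step-size. Its fluctuations stay below a multiple of the identity whatever the conditioning, and its averaged iterates behave like those of a semi-stochastic recursion. General convex losses do not have this noise structure, but we show that it can be added at the cost of a constant factor in privacy and accuracy.

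The paper is organized around three results:

- Section 3.3 gives a high-accuracy sampler for Gibbs measures with structured noise. It needs neither smoothness nor a warm start.
- Section 3.4 reduces private optimization to such measures, and obtains the optimal rates with $\tilde O(n+d)$ oracle calls. This is near-linear for all $n\gtrsim d$, and so throughout the range where privacy is statistically free.
- Section 4 compares this count with earlier ones. For $\varepsilon=1$, it is polynomially smaller whenever $\sqrt n\ll d\ll n^{4/3}$.

Appendix A outlines the argument. Appendices B and C contain the full proofs.

## 2. Learning with differential privacy

### 2.1. Losses and oracle

A dataset is a list $\xi_1,\dots,\xi_n$, and $f_i=f(\cdot,\xi_i)$. We work under two assumptions.

**(A1)** Each $f(\cdot,\xi)$ is convex and $G$-Lipschitz on $\mathbb R^d$. An oracle call at $(x,i)$ returns $f_i(x)$ and a subgradient $\nabla f_i(x)$, which is a fixed measurable function of $(x,\xi_i)$.

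**(A2)** The domain $\mathcal X\subset\mathbb R^d$ is closed and convex, has diameter at most $R$, and admits a Euclidean projection oracle.

An algorithm $\mathcal M$ is $(\varepsilon,\delta)$-private if $\mathbb P(\mathcal M(S)\in E)\le e^\varepsilon\,\mathbb P(\mathcal M(S')\in E)+\delta$ for all events $E$ and all datasets $S,S'$ that differ in one entry. We take $\varepsilon\in(0,1]$ and $\delta\in(0,1/2]$, and set
$$\varrho=\frac{\varepsilon}{5\sqrt{\log(2/\delta)}} .$$
Computations use exact real arithmetic.

### 2.2. Minimization problems

The empirical risk is $F_n=\frac1n\sum_i f_i$. For i.i.d. data with an integrable loss, the population risk is $F=\mathbb E f(\cdot,\xi)$. Both will be minimized over $\mathcal X$ through unconstrained problems of the form
$$P(x)=F_n(x)+\tfrac\mu2\|x-z\|^2,\tag{2.1}$$
where $z\in\mathbb R^d$ and $\mu>0$ are public.

### 2.3. Log-concave measures

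For a convex function $u$, let $D_u(y,x)=u(y)-u(x)-\langle\nabla u(x),y-x\rangle\ge0$. We write $H$ for differential entropy, $\mathrm{KL}$ for relative entropy and $W_2$ for the quadratic Wasserstein distance. The following facts are known.

**Proposition 1** ([8]; [12, Proposition 1.1]). *Let $U:\mathbb R^d\to\mathbb R$ be 1-strongly convex, and let $Y\sim\pi\propto e^{-U}$.*

*(a) If $w$ is 1-Lipschitz, then $\mathbb E e^{\theta(w(Y)-\mathbb Ew(Y))}\le e^{\theta^2/2}$ for all $\theta\in\mathbb R$.*

*(b) For any law $\nu$, the infimum of $\mathbb E D_U(X,Y)$ over couplings with $X\sim\nu$ is at most $\mathrm{KL}(\nu\|\pi)$. In particular, $W_2^2(\nu,\pi)\le2\,\mathrm{KL}(\nu\|\pi)$.*

## 3. Stochastic approximation with structured noise

### 3.1. Gibbs measures with added curvature

Fix an integer $N\ge N_0$, where $N_0$ is a large universal constant, and let $A=\log(4N)$. Define $\psi$ on $[0,\infty)$ by
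$$\psi(0)=0,\qquad \psi'(t)=\frac98+\frac18\min\Big\{\frac{\log(1+t)}A,\,1\Big\}.$$
This function is almost linear, since $9/8\le\psi'\le5/4$. However, it has curvature $\psi''(t)=1/(8A(1+t))$ on $[0,3N]$. Our targets have the following form.

**(A3)** We have $\pi\propto e^{-U}$, with $U(x)=\frac12\|x\|^2+\sum_{i=1}^n u_i(x)$ and $u_i=\psi\circ t_i$. Each $t_i:\mathbb R^d\to[0,\infty)$ is convex and 1-Lipschitz, with $t_i(0)\le N$. Moreover, $N\ge5(n+d)$.

The cost of sampling will depend on $V=\sum_i\mathbb E_\pi t_i$.

### 3.2. A least-mean-squares sampler

Set
$$\iota=\frac1{400A},\qquad\omega=\frac\iota{24A},\qquad\kappa=10^4A^2,\qquad m=N^{10},\qquad s=\frac4m,$$
$$\zeta(\ell)=\omega\log\big(1+e^{(\ell-\iota)/\omega}\big),\qquad\chi(\ell)=\zeta(\ell)-\zeta(-\ell),\qquad c(\ell)=\ell-\chi(\ell).$$
The function $c$ is odd and increases from $-\iota$ to $\iota$. It is a smooth version of clipping.

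Given *levels* $\Lambda\in[1,8N]^n$, put $\lambda_i=\kappa\Lambda_i$, $\lambda=\sum_i\lambda_i$ and $g_i=2\nabla u_i/\lambda_i$. A *trajectory* from $x_0$ draws $v_0\sim\mathcal N(0,I)$ and performs the following steps for $k=1,\dots,m$:

1. Set $x_k=x_{k-1}+sv_{k-1}$ and $w_k=v_{k-1}-sx_k$.
2. Select at most one index, choosing $i$ with probability $s\lambda_i$.
3. If $i$ is selected, then with probability $\frac12\big(1+c(\langle g_i(x_k),w_k\rangle)\big)$ apply a *kick* $v_k=w_k-\tau_kg_i(x_k)$, where $\tau_k$ is a fresh standard exponential variable. In all other cases, set $v_k=w_k$.

The trajectory returns $x_k$ for an independent $k\in\{1,\dots,m-1\}$, drawn with probability proportional to $m-k$. A *run* starts from a fresh $\mathcal N(0,I)$ point and chains $\lceil30A\rceil$ trajectories.

The *sampler* starts with all levels equal to 1 and repeats the following $\lceil10A\rceil$ times: perform a run, and use its output $X$ to reset
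$$\Lambda_i=8\min\{t_i(X)+10A,\ N\}.\tag{3.1}$$
It then returns the output of one more run.

**Running time.** A trajectory makes $4\lambda$ oracle calls on average. Between calls, the recursion applies a fixed $2\times2$ matrix to each pair of coordinates, a geometric number of times. Repeated squaring gives a cost of $O(d+\log N)$ operations per call.

**Connection with least squares.** Suppose that clipping is inactive and $i$ is selected. Then the mean of $v_k$ is $(I-\frac12g_i\otimes g_i)w_k-\frac12g_i$. This is an LMS step with feature $g_i$, and $x_k$ is a running sum of LMS iterates. The increment has second moment close to $g_i\otimes g_i$, which balances the contraction at identity covariance. This corresponds to the bound $\gamma\sigma^2I$ on the noise process in [13].

For twice differentiable $t_i$ with $t_i(x)\le\min\{\Lambda_i,3N\}$, the curvature of $\psi$ also gives
$$\sum_i\lambda_i\,g_i(x)\otimes g_i(x)\preccurlyeq\nabla^2U(x).\tag{3.2}$$
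This is our counterpart of their assumption $\mathbb E[\Xi\otimes\Xi]\preccurlyeq\sigma^2\Sigma$. The proofs use a form of (3.2) that needs no differentiability.

### 3.3. Main result (sampling)

**Theorem 1.** *Assume **(A3)**. The output of the sampler is within total variation distance $1/N$ of $\pi$. The expected number of evaluations of pairs $(t_i,\nabla t_i)$ is $O\big((n+V)\log^5N\big)$.*

Two comments are in order.

- **Dimension.** Apart from logarithms, it enters only through $V$.
- **Levels.** They depend on all the data, but they do not change the target. They therefore need not be private.

### 3.4. Main results (privacy)

Consider (2.1). After translation and rescaling, we may take $z=0$ and $G=\mu=1$. Let $\beta=n^2\varrho^2/4$. If $\beta\le d$, return $0$. Otherwise set
$$N=\lceil N_0n^2/\delta\rceil,\qquad J=\lfloor\log_2(\beta/d)\rfloor,\qquad\beta_j=2^{j-J}\beta,\qquad\varphi(t)=\psi(t)-t.$$
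Start from $z_{-1}=0$. For $j=0,\dots,J$, define
$$t_i(x)=\frac{\beta_j}nD_{f_i}(x,z_{j-1}),\qquad\pi_j(x)\propto\exp\Big(-\beta_jP(x)-\sum_i\varphi(t_i(x))\Big).\tag{3.3}$$
An affine change of variables puts $\pi_j$ in the form **(A3)** (Appendix C.1). Draw $z_j$ with the sampler, and replace it by $0$ if its norm exceeds 4. The output is $z_J$.

**Theorem 2.** *Assume **(A1)**. This algorithm is $(\varepsilon,\delta)$-private and makes $O\big((n+d)\log^6(n/\delta)\big)$ oracle calls in expectation. In the original units, its output $x$ satisfies*
$$\mathbb EP(x)-\min P\le\frac{16\,G^2d}{\mu\,n^2\varrho^2}.$$

**Corollary 1** (Optimal rates). *Assume **(A1–2)** and $n\ge2$. There are $(\varepsilon,\delta)$-private algorithms that use $O\big((n+d)\log^7(n/\delta)\big)$ oracle calls and projections in expectation, and return $x\in\mathcal X$ with, respectively,*
$$\mathbb EF_n(x)-\min_{\mathcal X}F_n=O\Big(GR\,\frac{\sqrt{d\log(1/\delta)}}{n\varepsilon}\Big)$$
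*for every dataset, and*
$$\mathbb EF(x)-\min_{\mathcal X}F=O\Big(\frac{GR}{\sqrt n}+GR\,\frac{\sqrt{d\log(1/\delta)}}{n\varepsilon}\Big)$$
*for i.i.d. data.*

We add three comments.

- **Statistical accuracy.** These are the rates of [4, 5], with no extra logarithm.
- **Role of the penalty.** The term $\varphi(t_i)$ involves only observation $i$ and a point already released, so it is compatible with privacy. It is at most a quarter of a Bregman divergence, so its bias contracts from round to round.
- **Scope.** Privacy concerns the output and not the running time. When $d\gg n$, the count $\tilde O(d)$ is no longer near-linear.

## 4. Links with existing results

### 4.1. Private optimization

The table lists oracle counts for the optimal population risk with a non-smooth loss, at $\varepsilon=1$ and without logarithms.

| Method | Oracle calls | At $d=n$ |
|---|---|---|
| Localization [15], noisy SGD [3] | $n^2$ | $n^2$ |
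| Exponential mechanism [16] (values only) | $\min\{n^2,nd\}$ | $n^2$ |
| Asi et al. [1] | $\min\{n^{3/2},n^2/\sqrt d\}$ | $n^{3/2}$ |
| Kulkarni, Lee and Liu [19] | $\min\{n^{5/4}d^{1/8},n^{3/2}/d^{1/8}\}$ | $n^{11/8}$ |
| Carmon et al. [9] | $n+\min\{(nd)^{2/3},n^{4/3}\}$ | $n^{4/3}$ |
| This paper | $n+d$ | $n$ |

Like [9, 19], we evaluate the losses outside $\mathcal X$. Unlike them, we also use loss values.

Menart and Nikolov [21] prove a lower bound of order $\min\{\sqrt d/\alpha^2,d/\log(1/\alpha)\}$ at accuracy $\alpha\ge1/\sqrt d$. It applies to methods that see only privatized gradients, a class that does not contain ours.

Regularized Gibbs measures were shown to give optimal private rates in [16], and the privacy proof by concentration goes back to [22]. The passage from empirical to population risk is the localization of [1, 15]. Subtracting linearizations at a reference point is the variance reduction of [18].

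### 4.2. Sampling

Compensating gradient noise by friction appears in [10], and exact subsampling with Poisson clocks in [6]. The closest precursors of our kicks are the velocity-jump processes of Monmarché, Rousset and Zitt [24].

The idea of proving entropy decay through the second time derivative of $W_2^2$ is due to Lu [20]. Its use for Hamiltonian trajectories of random duration appears in [23]. Both works concern exact dynamics with full gradients. Lemma 4 below is a known consequence of the dynamic formulation of entropic transport (see [11]). We prove it in the generality we need, using the integral maximum principle [17].

The new ingredients are the penalty in (3.3), the treatment of large stochastic kicks in the entropy argument, and the calibration of the levels.

## 5. Conclusion

For $n\gtrsim d$, non-smooth convex losses can be learned privately at the optimal rate in a polylogarithmic number of passes. Three questions remain. (a) We do not know whether a near-linear count is possible for $n\ll d\ll n^2\varepsilon^2$. (b) Our constants and logarithmic factors are too large for practical use, and we report no experiments. (c) It would be useful to dispense with loss values and with evaluations outside the domain.

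## Appendix A. Outline of the proofs

Replacing the kicks by the force $-\sum_i\nabla u_i$ gives Hamiltonian dynamics. This plays the role of the semi-stochastic recursion of [13]. Along these dynamics, relative entropy is conserved in phase space, and convexity transfers part of it from the position to the velocity. Resampling the velocity discards that part.

The true recursion differs by a residual force, which is handled as follows.

| Quantity | Controlled by | Statement |
|---|---|---|
| Relative entropy of $(x,v)$ | Balance between LMS contraction and noise | Lemmas 2 and 3 |
| Transfer to the velocity | Entropic transport inequality | Lemma 4 |
| Residual force | Added curvature and dissipated entropy | Lemma 1, Proposition 2 |
| Levels that are too low | Repeated runs | Lemma 5 |

## Appendix B. Proof of Theorem 1

All implicit constants are universal.

### B.1. Preliminary remarks

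Let $Y\sim\pi$. The minimizer $y_0$ of $U$ satisfies $\|y_0\|\le5n/4$. Strong convexity and integration by parts give
$$\mathbb E\|Y-y_0\|^2\le\mathbb E\langle\nabla U(Y),Y-y_0\rangle=d.$$
Hence $(\mathbb E\|Y\|^2)^{1/2}\le N/4$. With Proposition 1(a), this yields
$$\mathbb P(\|Y\|>N)\le e^{-N^2/4},\qquad\mathbb E\,t_i(Y)^2\le4N^2,\qquad V\le N^2.\tag{B.1}$$
Our parameters satisfy
$$\lambda=O(N^3),\qquad s\lambda\le\tfrac12,\qquad\|g_i\|^2\le\Big(\frac5{2\kappa}\Big)^2\le\frac{\iota\omega}4.\tag{B.2}$$

For $x,y\in\mathbb R^d$, write $a_i=t_i(x)$ and $b_i=t_i(y)$, and define
$$\Omega_i=\frac{(a_i-b_i)^2}{1+\max\{a_i,b_i\}},\qquad\Psi=\frac12\|x-y\|^2+\sum_i\min\{D_\psi(a_i,b_i),D_\psi(b_i,a_i)\}.$$
The chain rule gives
$$\begin{aligned}D_{u_i}(y,x)&=D_\psi(b_i,a_i)+\psi'(a_i)D_{t_i}(y,x),\\ \langle\nabla u_i(x),x-y\rangle&=\psi'(a_i)(a_i-b_i)+\psi'(a_i)D_{t_i}(y,x).\end{aligned}\tag{B.3}$$
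In particular, $\Psi\le\min\{D_U(x,y),D_U(y,x)\}$.

**Lemma 1.** *We have $\sum_i\Omega_i\le16A\,\Psi+n^2\mathbf 1\{\|y\|>N\}$.*

*Proof.* In all cases, $\sum_i\Omega_i\le\sum_i|a_i-b_i|\le n\|x-y\|$. If $\|x-y\|\ge n$, this is at most $2\Psi$. If $\|x-y\|<n$, it is at most $n^2$, which settles the case $\|y\|>N$. In the remaining case, $a_i,b_i\le3N$. The formula for $\psi''$ then shows that both Bregman divergences of $\psi$ are at least $\Omega_i/(16A)$. ∎

### B.2. Noise process

Let $\tau$ be a standard exponential variable.

**Lemma 2.** *For $\ell\in\mathbb R$ and $0\le\gamma\le\iota\omega/4$,*
$$\chi(\ell)-(1+c(\ell))\,\mathbb E\chi(\ell-\gamma\tau)\le N^{-12}.$$

*Proof.* We have $0\le\zeta'\le\zeta/\omega$ and $\zeta(\ell)\le\omega e^{(\ell-\iota)/\omega}$. Thus $\zeta(\iota/2)\le\omega N^{-12}$ and $c(\iota/2)\ge\iota/4$.

Put $\ell'=\ell-\gamma\tau$. Integration by parts gives $\chi(\ell)-\mathbb E\chi(\ell')=\gamma\,\mathbb E\chi'(\ell')$. The quantity to be bounded is therefore at most
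$$\big(\iota/4-c(\ell)\big)\,\mathbb E\zeta(\ell')+\big(\iota/4+c(\ell)\big)\,\mathbb E\zeta(-\ell').$$
The first term is non-positive if $\ell\ge\iota/2$. Otherwise, $\mathbb E\zeta(\ell')\le\omega N^{-12}$. The second term is non-positive if $\ell\le-\iota/2$. Otherwise,
$$\mathbb E\zeta(-\ell')\le\omega N^{-12}\,\mathbb Ee^{\iota\tau/4}\le2\omega N^{-12}.$$
Both coefficients are at most $5\iota/4$, and the claim follows. ∎

Until the end of Section B.4, consider one trajectory with fixed levels, started from $x_0\sim\nu$ with $\mathrm{KL}(\nu\|\pi)\le N^2$. Define
$$K_k=\mathrm{KL}(\mathrm{law}(x_k)\,\|\,\pi),\qquad\mathcal E_k=\mathrm{KL}\big(\mathrm{law}(x_k,v_k)\,\|\,\pi\otimes\mathcal N(0,I)\big).$$
Then $K_k\le\mathcal E_k$ and $K_0=\mathcal E_0$.

We first record crude moment bounds. The linear map in step 1 has norm at most $1+2s^2$, so its first $m$ powers have norm at most 2. A kick has norm at most $\tau_k$, and the number of selections is binomial with mean $4\lambda$. Proposition 1(b) gives $\mathbb E\|x_0\|^2=O(N^2)$. Consequently,
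$$\mathbb E\|x_k\|^2+\mathbb E\|v_k\|^2=O(N^6),\qquad|\mathbb EU(x_k)-\mathbb EU(x_{k-1})|=O(N^{-4}).\tag{B.4}$$

Write $c_{k,i}=c(\langle g_i(x_k),w_k\rangle)$. The next lemma holds for arbitrary test functions, which will be chosen later.

**Lemma 3.** *Let $h_{k,i}\in[-1,1]$ be measurable functions of $x_k$, and put $Q_{k,i}=c_{k,i}h_{k,i}-(e^{h_{k,i}}-1-h_{k,i})$. Then, for all $j\le m$,*
$$\mathcal E_j+\sum_{k=1}^j\sum_i\frac{s\lambda_i}2\,\mathbb EQ_{k,i}\le K_0+O(N^{-4}).$$
*In particular, $\mathcal E_j\le K_0+O(N^{-4})$.*

*Proof.* Fix $k$ and drop it from the notation. Put $\ell_i=\langle g_i(x),w\rangle$ and $\gamma_i=\|g_i(x)\|^2$. Up to a constant, $\mathcal E_k$ is the mean energy $\mathbb E[U(x)+\frac12\|v\|^2]$ minus $H(x,v)$. We assume inductively that $\mathcal E_{k-1}<\infty$.

*Energy.* By convexity, $U(x)-U(x_{k-1})\le s\langle x+\sum_i\nabla u_i(x),v_{k-1}\rangle$. Also,
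$$\tfrac12\|w\|^2-\tfrac12\|v_{k-1}\|^2=-s\langle x,v_{k-1}\rangle+\tfrac12s^2\|x\|^2.$$
Step 1 therefore raises the energy by at most
$$\sum_i\frac{s\lambda_i}2\ell_i+s^2(\|x\|^2+n^2).\tag{B.5}$$
Given $(x,w)$, steps 2 and 3 change it on average by
$$-\sum_i\frac{s\lambda_i}2(1+c_i)(\ell_i-\gamma_i).\tag{B.6}$$

*Entropy.* Step 1 preserves volume, and hence entropy. For the other steps, set
$$\Theta=h_i-\int_0^\tau c(\ell_i-\gamma_ir)\,dr$$
if a kick with index $i$ occurs, and $\Theta=0$ if there is no kick. We claim that, for fixed $x$ and any $\Phi\ge0$,
$$\int\mathbb E[e^\Theta\Phi(v)\mid x,w]\,dw=\int\Phi(v)\rho(x,v)\,dv,\tag{B.7}$$
where
$$\rho(x,v)=1+\sum_i\frac{s\lambda_i}2\big(e^{h_i}-1-c(\langle g_i(x),v\rangle)\big).$$
The event without a kick contributes $1-\sum_i\frac{s\lambda_i}2(1+c(\langle g_i,v\rangle))$ to $\rho$. For a kick with index $i$, substitute $w=v+\tau g_i$ and let $q(r)=1+c(\langle g_i,v\rangle+\gamma_ir)\ge1-\iota$. Its contribution is
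$$\frac{s\lambda_i}2e^{h_i}\int_0^\infty q(\tau)\,e^{-\int_0^\tau q(r)dr}\,d\tau=\frac{s\lambda_i}2e^{h_i}.$$
This proves (B.7).

Let $p$ be the density of $(x,w)$. By (B.7), the pair $(x,v)$ also has a density $p'$. Taking $\Phi=p'(x,\cdot)/\rho(x,\cdot)$ and integrating over $x$ gives
$$\mathbb E\Big[\frac{e^\Theta\,p'(x,v)}{\rho(x,v)\,p(x,w)}\Big]\le1.$$
Since $\Theta$ and $\log p$ are integrable and $\log\rho$ is bounded, the positive part of $\log p'$ is integrable. Its negative part is integrable by (B.4). Jensen's inequality now gives
$$H(x,w)-H(x,v)\le\mathbb E[\rho(x,v)-1]-\mathbb E\Theta.$$
A kick has probability at most $s\lambda$ and changes $\rho$ by at most $s\lambda$. Moreover, $\mathbb E_\tau\int_0^\tau c(\ell-\gamma r)\,dr=\mathbb E_\tau c(\ell-\gamma\tau)$. Hence
$$H(x,w)-H(x,v)\le\sum_i\frac{s\lambda_i}2\,\mathbb E\Big[e^{h_i}-1-c_i-(1+c_i)\big(h_i-\mathbb E_\tau c(\ell_i-\gamma_i\tau)\big)\Big]+s^2\lambda^2.\tag{B.8}$$

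*Conclusion.* Add (B.5), (B.6) and (B.8). Inside the expectation, the coefficient of $s\lambda_i/2$ is
$$\chi(\ell_i)-(1+c_i)\,\mathbb E_\tau\chi(\ell_i-\gamma_i\tau)-Q_i\le N^{-12}-Q_i,$$
by Lemma 2 and (B.2). Over at most $m$ steps, the errors add up to $2\lambda N^{-12}+O(sN^6)=O(N^{-4})$. ∎

### B.3. A lemma on transport

Let $I(X;Y)$ denote mutual information.

**Lemma 4.** *Let $X$ and $Y$ have densities $p$ and $q$, with finite second moments and finite entropies. For every $\eta>0$,*
$$W_2^2(p,q)\le\mathbb E\|X-Y\|^2+\eta\big[2I(X;Y)-H(X)-H(Y)+d\log(2\pi\eta)\big].$$

*Proof.* Let $\phi_0$ be bounded and Lipschitz, and put $\phi_r(y)=\inf_x\{\phi_0(x)+\|x-y\|^2/(2r)\}$. This function is bounded and Lipschitz on $[0,1]\times\mathbb R^d$, and $\partial_r\phi=-\frac12\|\nabla\phi\|^2$ almost everywhere. By Kantorovich duality, $\frac12W_2^2(p,q)$ is the supremum of $\mathbb E[\phi_1(Y)-\phi_0(X)]$ over such $\phi_0$ (see [7, 26]).

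Let $u_r$ solve $\partial_ru=\frac\eta2\Delta u$ with $u_0=\sqrt p\,e^{-\phi_0/\eta}\in L^2$. For almost every $r>0$, integration by parts gives
$$\frac d{dr}\int u_r^2e^{2\phi_r/\eta}=-\eta\int\|\nabla u_r+u_r\nabla\phi_r/\eta\|^2e^{2\phi_r/\eta}\le0.$$
Thus $\int u_1^2e^{2\phi_1/\eta}\le1$. By the Cauchy–Schwarz inequality, the function
$$\sqrt{p(x)q(y)}\;(2\pi\eta)^{-d/2}\exp\Big(\frac{\phi_1(y)-\phi_0(x)-\|x-y\|^2/2}\eta\Big)$$
has integral at most 1. The relative entropy of the law of $(X,Y)$ with respect to it is therefore non-negative. This reads
$$\mathbb E[\phi_1(Y)-\phi_0(X)]\le\tfrac12\mathbb E\|X-Y\|^2+\tfrac\eta2\big[2I(X;Y)-H(X)-H(Y)+d\log(2\pi\eta)\big].$$
Taking the supremum over $\phi_0$ concludes the proof. ∎

### B.4. Contraction along one trajectory

We measure how far the levels fall short by
$$\mathcal D(\Lambda)=\sum_i\mathbb E_\pi\big[t_i\,\mathbf 1\{t_i>\Lambda_i/2\}\big]\le V.$$

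**Proposition 2.** *The law $\nu'$ of the point returned by the trajectory satisfies*
$$\mathrm{KL}(\nu'\|\pi)\le\tfrac45K_0+\tfrac\iota2\,\mathcal D(\Lambda)+O(N^{-4}).$$

*Proof.* Let $\mathcal W_k=W_2^2(\mathrm{law}(x_k),\pi)$. Since $x_k$ has a density, Brenier's theorem [26] provides a function $Y_k$ of $x_k$ with $Y_k\sim\pi$ and $\mathbb E\|x_k-Y_k\|^2=\mathcal W_k$. All entropies below are finite by Lemma 3 and (B.4). Fix $1\le k\le m-1$.

*Main term.* Apply Lemma 4 to $(x_{k+1},Y_k)$ with $\eta=s^2$. By data processing,
$$I(x_{k+1};Y_k)\le I(x_{k+1};x_k)=H(x_{k+1})-H(v_k\mid x_k)-d\log s.$$
We also have $\mathbb E\|v_k\|^2-2H(v_k\mid x_k)+d\log(2\pi)=2(\mathcal E_k-K_k)$. Expanding $\|x_k+sv_k-Y_k\|^2$, we obtain
$$\mathcal W_{k+1}\le\mathcal W_k+2s\,\mathbb E\langle v_k,x_k-Y_k\rangle+s^2\big[2(\mathcal E_k-K_k)+H(x_{k+1})-H(\pi)\big].$$

The same argument applies to $x_{k-1}=x_k-sv_{k-1}$. The pair $(x_k,v_{k-1})$ has the same entropy as $(x_{k-1},v_{k-1})$, so by (B.4) its relative entropy is $\mathcal E_{k-1}+O(N^{-4})$. Thus
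$$\mathcal W_{k-1}\le\mathcal W_k-2s\,\mathbb E\langle v_{k-1},x_k-Y_k\rangle+s^2\big[2(\mathcal E_{k-1}-K_k)+H(x_{k-1})-H(\pi)+O(N^{-4})\big].$$

Add the two inequalities and use the identities
$$H(x_j)-H(\pi)=\mathbb EU(x_j)-\mathbb E_\pi U-K_j,$$
$$\mathbb E[v_k-v_{k-1}\mid x_k,v_{k-1}]=-s\nabla U(x_k)-s\sum_ic_{k,i}\nabla u_i(x_k).$$
With Lemma 3 and (B.4), this gives
$$\frac{\mathcal W_{k+1}-2\mathcal W_k+\mathcal W_{k-1}}{2s^2}\le2K_0-2K_k-\frac{K_{k+1}+K_{k-1}}2+\mathbb E\mathcal R_k+O(N^{-4}),\tag{B.9}$$
where
$$\mathcal R_k=-D_U(Y_k,x_k)-\sum_ic_{k,i}\langle\nabla u_i(x_k),x_k-Y_k\rangle.$$

*Residual term.* Use the notation of Section B.1 with $(x,y)=(x_k,Y_k)$, and put $r_i=\psi'(a_i)(a_i-b_i)$. Since $1+c_{k,i}\ge0$, (B.3) gives
$$\mathcal R_k\le-\Psi-\sum_ic_{k,i}r_i.$$
Let $\theta_k=8(m-k)/m$. We choose the test functions of Lemma 3 according to two cases.

If $\max\{a_i,b_i\}\le\Lambda_i$, take $h_{k,i}=-\theta_kr_i/\lambda_i$. Then $|h_{k,i}|\le10/\kappa\le1$. As $e^h-1-h\le h^2$ on $[-1,1]$,
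$$-c_{k,i}r_i\le\frac{\lambda_i}{\theta_k}Q_{k,i}+\frac{\theta_kr_i^2}{\lambda_i}\le\frac{\lambda_i}{\theta_k}Q_{k,i}+\frac{25}\kappa\Omega_i.$$

If $\max\{a_i,b_i\}>\Lambda_i\ge1$, take $h_{k,i}=0$, so that $Q_{k,i}=0$. When the smaller of $a_i,b_i$ is at most half the larger, we have $|a_i-b_i|\le4\Omega_i$. Otherwise, $|a_i-b_i|\le b_i$ and $b_i>\Lambda_i/2$. Since $|c_{k,i}|\le\iota$,
$$-c_{k,i}r_i\le5\iota\,\Omega_i+\tfrac54\iota\,b_i\mathbf 1\{b_i>\Lambda_i/2\}.$$

Both $25/\kappa$ and $5\iota$ are at most $1/(16A)$. Lemma 1 and (B.1) therefore give
$$\mathbb E\mathcal R_k\le\frac1{\theta_k}\sum_i\lambda_i\,\mathbb EQ_{k,i}+\tfrac54\iota\,\mathcal D(\Lambda)+O(N^{-4}).\tag{B.10}$$

*Summation.* Multiply (B.9) by $s^2(m-k)$ and sum over $1\le k\le m-1$. The total weight is $S=8(1-1/m)\ge7$. Let $\bar K$ be the weighted mean of the $K_k$. There are three terms to examine.

- The left side sums to $\frac12[\mathcal W_m-\mathcal W_0-m(\mathcal W_1-\mathcal W_0)]$. Since $v_0$ is centered and independent of $x_0$, we have $\mathcal W_1\le\mathcal W_0+s^2d$. By Proposition 1(b), the sum is at least $-K_0-O(N^{-4})$.
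- Since $s^2(m-k)/\theta_k=s/2$, Lemma 3 bounds the total contribution of the $Q_{k,i}$ in (B.10) by $K_0+O(N^{-4})$.
- After a shift of indices, the terms $(K_{k+1}+K_{k-1})/2$ sum to at least $S\bar K-s^2mK_1/2=S\bar K-O(N^{-4})$.

Altogether,
$$3S\bar K\le(2S+2)K_0+\tfrac54S\iota\,\mathcal D(\Lambda)+O(N^{-4}).$$
Finally, $(2S+2)/(3S)\le16/21<4/5$, and $\mathrm{KL}(\nu'\|\pi)\le\bar K$ by convexity. ∎

### B.5. Calibration of the levels

Since $u_i\ge0$,
$$\mathrm{KL}(\mathcal N(0,I)\|\pi)\le\sum_i\mathbb E_{\mathcal N(0,I)}u_i\le\tfrac54n(N+\sqrt d)\le N^2.$$
Proposition 2 preserves this bound, because $\mathcal D\le N^2$. Applying it $\lceil30A\rceil$ times shows that the output law $\nu_\Lambda$ of a run satisfies
$$\mathrm{KL}(\nu_\Lambda\|\pi)\le\tfrac52\iota\,\mathcal D(\Lambda)+O(N^{-4}).\tag{B.11}$$

**Lemma 5.** *Let $X\sim\nu_\Lambda$, and define $\Lambda'$ from $X$ by (3.1). Then*
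$$\mathbb E\,\mathcal D(\Lambda')\le\tfrac3{10}\mathcal D(\Lambda)+O(N^{-3}),\qquad\mathbb E\sum_i\Lambda_i'=O(V+nA).$$

*Proof.* By Proposition 1(b), we can couple $X$ with $Y'\sim\pi$ so that $\mathbb ED_U(X,Y')\le\mathrm{KL}(\nu_\Lambda\|\pi)+N^{-4}$. Use the notation of Section B.1 for the pair $(X,Y')$. Lemma 1, (B.1) and (B.11) give
$$\mathbb E\sum_i\Omega_i\le\tfrac1{10}\mathcal D(\Lambda)+O(N^{-3}).\tag{B.12}$$

Let $Y\sim\pi$ be independent of $(X,Y')$. Let $\mathcal B$ be the event that $\|Y\|>N$ or that $|t_i(Y)-b_i|>10A$ for some $i$. By Proposition 1(a),
$$\mathbb P(\mathcal B)\le e^{-N^2/4}+4ne^{-25A^2/2}=O(N^{-11}).$$
The Cauchy–Schwarz inequality and (B.1) then give $\mathbb E[\mathbf 1_{\mathcal B}\sum_it_i(Y)]=O(N^{-3})$.

Outside $\mathcal B$, we have $t_i(Y)\le2N$. There, $t_i(Y)>\Lambda_i'/2$ forces $t_i(Y)>4a_i+40A$, and so $b_i>4a_i+30A$. It follows that $\Omega_i\ge b_i/2$ and $t_i(Y)\le4b_i/3\le3\Omega_i$. With (B.12), this proves the first claim.

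If $a_i>\max\{2b_i,1\}$, then $\Omega_i\ge a_i/8$. Thus $a_i\le2b_i+1+8\Omega_i$ in all cases. The second claim follows from (B.12) and $\mathcal D\le V$. ∎

Each run uses fresh randomness, so (B.11) and Lemma 5 apply conditionally on its levels. After $\lceil10A\rceil$ updates, $\mathbb E\mathcal D=O(N^{-3})$. By (B.11) and convexity, the final output has relative entropy $O(N^{-3})$ with respect to $\pi$. Pinsker's inequality bounds the total variation distance by $1/N$ for $N\ge N_0$.

There are $O(A^2)$ trajectories. Each makes $4\kappa\,\mathbb E\sum_i\Lambda_i=O(A^2(V+nA))$ calls on average, and the updates of the levels add $O(nA)$ calls. This proves Theorem 1. ∎

## Appendix C. Proofs of the privacy results

### C.1. Proof of Theorem 2

We keep the normalization $z=0$, $G=\mu=1$. The minimizer $\hat x$ of $P$ satisfies $\|\hat x\|\le1$ and $P(0)-P(\hat x)\le1/2$. The claimed error bound is $4d/\beta$, so the case $\beta\le d$ is immediate. Assume that $d<\beta$. Then $d\le\beta_0<2d$ and $\beta\le n^2/100$.

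**Reduction to (A3).** Let $\bar g=\frac1n\sum_i\nabla f_i(z_{j-1})$. Up to a constant, the potential in (3.3) is
$$\frac{\beta_j}2\|x+\bar g\|^2+\sum_i\psi(t_i(x)).$$
In the variable $\sqrt{\beta_j}\,(x+\bar g)$, each $t_i$ is convex, non-negative and Lipschitz with constant $2\sqrt{\beta_j}/n\le1$. Its value at the origin is at most $10\beta_j/n\le N$, since $\|\bar g\|\le1$ and $\|z_{j-1}\|\le4$. Also $N\ge5(n+d)$. Theorem 1 therefore applies for every dataset and every history. One evaluation of $(t_i,\nabla t_i)$ costs two oracle calls.

**Privacy.** First suppose that each $\pi_j$ is sampled exactly. Given $z_{j-1}$, changing one observation adds to the potential a function $w$ that is $3\beta_j/n$-Lipschitz, because $0\le\varphi'\le1/4$. The potential is $\beta_j$-strongly convex.

The log-likelihood ratio of round $j$ is $Z_j=w(X)+\log\mathbb E_{\pi_j}e^{-w}$, where $X\sim\pi_j$. Two applications of Proposition 1(a) give, for $\theta\ge0$,
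$$\mathbb E[e^{\theta Z_j}\mid\text{past}]\le e^{\theta(\theta+1)\sigma_j^2/2},\qquad\sigma_j^2=9\beta_j/n^2.$$
We have $\sum_j\sigma_j^2\le\sigma^2:=18\beta/n^2=0.18\,\varepsilon^2/\log(2/\delta)$. Chernoff's bound yields
$$\mathbb P\Big(\sum_jZ_j>\varepsilon\Big)\le\exp\Big(-\frac{(\varepsilon-\sigma^2/2)^2}{2\sigma^2}\Big)\le\frac\delta2.$$
The exact procedure is thus $(\varepsilon,\delta/2)$-private.

On every dataset, the output of the actual algorithm is within total variation distance $(J+1)/N$ of the exact output. This increases the second privacy parameter by at most $(1+e^\varepsilon)(J+1)/N\le\delta/2$.

**Accuracy.** Define
$$B(x)=\frac1n\sum_iD_{f_i}(\hat x,x),\qquad\Gamma(x)=P(x)-P(\hat x)+B(x).$$
Then $0\le B(x)\le2\|x-\hat x\|$ and $\Gamma(x)\le\langle\nabla P(x),x-\hat x\rangle$.

Fix $z_{j-1}$, let $X\sim\pi_j$, and put $V_j=\sum_i\mathbb Et_i(X)$. Integration by parts gives
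$$d=\beta_j\,\mathbb E\langle\nabla P(X),X-\hat x\rangle+\sum_i\mathbb E\langle\nabla(\varphi\circ t_i)(X),X-\hat x\rangle.$$
Each $\varphi\circ t_i$ is convex, and $t/8\le\varphi(t)\le t/4$. Moreover, $\sum_it_i(\hat x)=\beta_jB(z_{j-1})\le\beta_j\Gamma(z_{j-1})$. Hence
$$\mathbb E\Gamma(X)+\frac{V_j}{8\beta_j}\le\frac d{\beta_j}+\frac14\Gamma(z_{j-1}).\tag{C.1}$$

If $\|x\|>4$, then $\Gamma(x)\ge\frac12\|x-\hat x\|^2\ge9/2$, whereas $\Gamma(0)\le5/2$. Replacing such a point by $0$ therefore decreases $\Gamma$. On the ball of radius 4 we have $\Gamma\le23$, so the sampling error adds at most $23/N\le d/\beta_j$. Thus
$$\mathbb E\Gamma(z_j)\le\frac{2d}{\beta_j}+\frac14\mathbb E\Gamma(z_{j-1}).$$
Since $\Gamma(0)\le8d/\beta_0$, induction gives $\mathbb E\Gamma(z_j)\le4d/\beta_j$. For $j=J$, this is the claimed error bound.

**Number of calls.** We have just shown that $\mathbb E\Gamma(z_{j-1})\le8d/\beta_j$, so (C.1) gives $\mathbb EV_j\le24d$. By Theorem 1, each of the $O(\log n)$ rounds costs $O((n+d)\log^5(n/\delta))$ calls on average. ∎

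### C.2. Proof of Corollary 1

Replace each loss by $f(\cdot,\xi)+G\,\mathrm{dist}(\cdot,\mathcal X)$. The new loss is convex and $2G$-Lipschitz, and it agrees with $f$ on $\mathcal X$. At any point, it dominates the value of $f$ at the projection onto $\mathcal X$. It therefore suffices to compete with points of $\mathcal X$ for the new losses, and then to project the output.

**Empirical risk.** Apply Theorem 2 with $z\in\mathcal X$. The excess risk is $O(\mu R^2+G^2d/(\mu n^2\varrho^2))$. Take $\mu=G\sqrt d/(Rn\varrho)$.

**Population risk.** We use the stability bound of [25, Corollary 13.8]. For $n$ i.i.d. convex $G'$-Lipschitz losses, the exact minimizer $\hat x$ of (2.1) satisfies, for every fixed $u$,
$$\mathbb EF(\hat x)\le F(u)+\frac\mu2\|u-z\|^2+\frac{4G'^2}{\mu n}.\tag{C.2}$$

Let $L=\lfloor\log_2n\rfloor$. Take disjoint batches of sizes $n_l=\lfloor n/2^l\rfloor$, and set $\mu_l=8^l\mu$, for $1\le l\le L$. Start from a fixed $y_0\in\mathcal X$. Let $y_l$ be the output of Theorem 2 on batch $l$, with center $y_{l-1}$ and parameter $\mu_l$, and let $\hat y_l$ be the corresponding exact minimizer.

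Each observation enters at most one phase, so the procedure is $(\varepsilon,\delta)$-private. Its expected number of calls is $O((n+d)\log^7(n/\delta))$. Theorem 2 and strong convexity give
$$\mathbb E\|y_l-\hat y_l\|^2=O\Big(\frac{G^2d}{\mu_l^2n_l^2\varrho^2}\Big).$$
Let $\hat y_0$ minimize $F$ over $\mathcal X$. Apply (C.2) in phase $l$ with $u=\hat y_{l-1}$, conditionally on the earlier phases. Summing the resulting geometric series, we obtain
$$\mathbb EF(\hat y_L)-F(\hat y_0)=O\Big(\mu R^2+\frac{G^2}\mu\Big(\frac1n+\frac d{n^2\varrho^2}\Big)\Big).$$
The remaining error is at most $2G\,\mathbb E\|y_L-\hat y_L\|=O(G^2\sqrt d/(\mu n^3\varrho))$, which is absorbed in this bound. The choice $\mu=(G/R)\big(n^{-1/2}+\sqrt d/(n\varrho)\big)$ completes the proof. ∎

## References

Items [20], [21] and [23] are cited from memory, for attribution only. No proof depends on them.

[1] H. Asi, V. Feldman, T. Koren and K. Talwar. Private stochastic convex optimization: optimal rates in $\ell_1$ geometry. *ICML*, 2021.

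[2] F. Bach and E. Moulines. Non-strongly-convex smooth stochastic approximation with convergence rate $O(1/n)$. *NIPS*, 2013.

[3] R. Bassily, V. Feldman, C. Guzmán and K. Talwar. Stability of stochastic gradient descent on nonsmooth convex losses. *NeurIPS*, 2020.

[4] R. Bassily, V. Feldman, K. Talwar and A. Thakurta. Private stochastic convex optimization with optimal rates. *NeurIPS*, 2019.

[5] R. Bassily, A. Smith and A. Thakurta. Private empirical risk minimization: efficient algorithms and tight error bounds. *FOCS*, 2014.

[6] J. Bierkens, P. Fearnhead and G. Roberts. The zig-zag process and super-efficient sampling for Bayesian analysis of big data. *Ann. Statist.*, 2019.

[7] S. Bobkov, I. Gentil and M. Ledoux. Hypercontractivity of Hamilton–Jacobi equations. *J. Math. Pures Appl.*, 2001.

[8] S. Bobkov and M. Ledoux. From Brunn–Minkowski to Brascamp–Lieb and to logarithmic Sobolev inequalities. *Geom. Funct. Anal.*, 2000.

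[9] Y. Carmon, A. Jambulapati, Y. Jin, Y. T. Lee, D. Liu, A. Sidford and K. Tian. ReSQueing parallel and private stochastic convex optimization. *FOCS*, 2023.

[10] T. Chen, E. Fox and C. Guestrin. Stochastic gradient Hamiltonian Monte Carlo. *ICML*, 2014.

[11] L. Chizat, P. Roussillon, F. Léger, F.-X. Vialard and G. Peyré. Faster Wasserstein distance estimation with the Sinkhorn divergence. *NeurIPS*, 2020.

[12] D. Cordero-Erausquin. Transport inequalities for log-concave measures, quantitative forms, and applications. *Canad. J. Math.*, 2017.

[13] A. Dieuleveut and F. Bach. Non-parametric stochastic approximation with large step-sizes. *Ann. Statist.*, 2016. arXiv:1408.0361.

[14] C. Dwork, F. McSherry, K. Nissim and A. Smith. Calibrating noise to sensitivity in private data analysis. *TCC*, 2006.

[15] V. Feldman, T. Koren and K. Talwar. Private stochastic convex optimization: optimal rates in linear time. *STOC*, 2020.

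[16] S. Gopi, Y. T. Lee and D. Liu. Private convex optimization via exponential mechanism. *COLT*, 2022.

[17] A. Grigor'yan. Integral maximum principle and its applications. *Proc. Roy. Soc. Edinburgh Sect. A*, 1994.

[18] R. Johnson and T. Zhang. Accelerating stochastic gradient descent using predictive variance reduction. *NIPS*, 2013.

[19] J. Kulkarni, Y. T. Lee and D. Liu. Private non-smooth ERM and SCO in subquadratic steps. *NeurIPS*, 2021.

[20] J. Lu. A sharp hypocoercive entropy decay estimate for underdamped Langevin dynamics. Preprint, 2026.

[21] M. Menart and A. Nikolov. On the gradient complexity of private optimization with private oracles. Preprint, 2025.

[22] K. Minami, H. Arai, I. Sato and H. Nakagawa. Differential privacy without sensitivity. *NIPS*, 2016.

[23] S. Mitra, V. Srinivasan, X. Wang and A. Wibisono. Accelerated mixing time of randomized Hamiltonian Monte Carlo. Preprint, 2026.

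[24] P. Monmarché, M. Rousset and P.-A. Zitt. Exact targeting of Gibbs distributions using velocity-jump processes. *Stoch. Partial Differ. Equ. Anal. Comput.*, 2023.

[25] S. Shalev-Shwartz and S. Ben-David. *Understanding Machine Learning*. Cambridge University Press, 2014.

[26] C. Villani. *Topics in Optimal Transportation*. American Mathematical Society, 2003.
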